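# Schubert varieties in loop Grassmannians of quivers and Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a quiver $Q$ without edge loops, Mirković, Yang and Zhao built a candidate $\mathcal G(Q)$ for the loop Grassmannian of the Kac–Moody algebra of $Q$. We show that an affinization of this algebra acts on $\mathcal G(Q)$, and we prove a Borel–Weil theorem. We construct Schubert varieties $\mathrm{Gr}^\lambda$ as normal integral schemes, in general of infinite type. The main result is that their transversal slices are the Coulomb branches of Braverman, Finkelberg and Nakajima. For affine $Q$ this produces Schubert varieties of the double affine Grassmannian.

## 0. Introduction

For a Dynkin quiver, Coulomb branches of quiver gauge theories are the transversal slices to Schubert varieties in a loop Grassmannian [BFN2]. For other quivers they are still called slices, but no space has been known in which they are slices. Here we construct one, starting from the loop Grassmannian $\mathcal G(Q)$ of [MYZ].

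**0.0.1. Loop Grassmannians of Kac–Moody algebras.** Let $\mathfrak g$ be the symmetric Kac–Moody algebra of a quiver $Q$ without edge loops. There have been three approaches to its loop Grassmannian.

Braverman and Finkelberg proposed to define only the slices [BF]. In [BFN2] these became the Coulomb branches $\mathcal M(\lambda,\mu)$; see the survey [Fi].

Bouthier and Vasserot use the quotient $G[t^{\pm1}]/G[t]$ for the minimal Kac–Moody group, and obtain a Satake equivalence in affine type [BV]. This quotient is a prestack whose Schubert cells are not representable. Computations of Muthiah suggest that minimal groups do not see the whole Coulomb branch [Mu].

The construction of [MYZ] gives an ind-scheme $\mathcal G(Q)$, assembled from zastava spaces. An action of the affinization on sections of $\mathcal O(1)$ is one of the expectations there, in quantum form. Dong identified these zastava spaces with compactified Coulomb branches without framing, and left open how to define slices in this approach [Do].

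**0.0.2. Results.** Let $V$ be the lattice Fock space of $Q$. For each weight $\mu$ it has an extremal vector $v_\mu$, which spans a line $L_\mu$. The modes of the vertex operators of simple roots generate an affinization $\widehat{\mathfrak g}\subset\mathrm{End}(V)$ of $\mathfrak g$. The non-negative modes generate the current algebra $\mathfrak g_{\mathcal O}$. For dominant $\lambda$ put
$$D(m,\lambda)=U(\mathfrak g_{\mathcal O})\,v_\lambda^{\otimes m},\qquad \mathrm{Gr}^\lambda=\mathrm{Proj}\bigoplus_{m\ge0}D(m,\lambda)^\vee ,$$
where $\vee$ is the graded dual. For Dynkin quivers these are the affine Demazure modules and the usual Schubert varieties.

**Theorem A.** *Let $\lambda$ and $\mu$ be dominant.*

*(a) $\mathrm{Gr}^\lambda$ is a normal integral scheme, and $H^0(\mathrm{Gr}^\lambda,\mathcal O(m))=D(m,\lambda)^\vee$ for $m\ge0$.*

*(b) $\mathrm{Gr}^\mu\subset\mathrm{Gr}^\lambda$ if and only if $\mu$ is a weight of the irreducible $\mathfrak g$-module with highest weight $\lambda$.*

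*(c) In that case there is a canonical map $\phi:\mathcal M(\lambda,\mu)\to\mathrm{Gr}^\lambda$ which sends a torus fixed point $o$ to $L_\mu$. This map and the inclusion of $\mathrm{Gr}^\mu$ extend to an isomorphism of formal neighborhoods*
$$(\mathrm{Gr}^\mu)^\wedge_{L_\mu}\times\mathcal M(\lambda,\mu)^\wedge_o\ \cong\ (\mathrm{Gr}^\lambda)^\wedge_{L_\mu}.$$
*The first factor is a formal disc, in general infinite dimensional.*

*(d) If moreover $(\mu+\beta,\beta)>0$ for all $0<\beta\le\lambda-\mu$, then $\phi$ is a locally closed embedding. This condition holds in finite type, and in affine type at positive level.*

*(e) The formal neighborhood of any $\mathbb C$-point of $\mathrm{Gr}^\lambda$ is the product of a formal disc and the formal neighborhood of a point of some $\mathcal M(\lambda,\nu)$ with $\nu$ dominant.*

Let $V^0\subset V$ be the part with weights in the root lattice, and put $V(m)=U(\widehat{\mathfrak g})v_0^{\otimes m}$.

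**Theorem B.** *(a) $\mathcal G(Q)$ is the sub-ind-scheme of $\mathbb P(V^0)$ given by the conditions $\tau^{\otimes m}\in V(m)$ for all $m$. In particular $\widehat{\mathfrak g}$ acts on it.*

*(b) $H^0(\mathcal G(Q),\mathcal O(m))=V(m)^*$ for $m\ge0$.*

*(c) The formal neighborhood in $\mathcal G(Q)$ of each of its points $L_\mu$ is formally smooth and homogeneous under $\widehat{\mathfrak g}$.*

*(d) The intersections $\mathrm{Gr}^\lambda\cap\mathbb P(V)$ are closed sub-ind-schemes of translates of $\mathcal G(Q)$, and the product decomposition of Theorem A(c) holds for them too.*

*Remarks.* (0) In affine type A the slices are Cherkis bow varieties [NT]. So the instanton spaces proposed in [BF] now occur as subschemes of Schubert varieties.

(1) Outside finite type $\widehat{\mathfrak g}$ is in general larger than a one-dimensional central extension of $\mathfrak g[t^{\pm1}]$; see the remark in 4.2.2.

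(2) The product decompositions are formal, as in the theorem of Grinberg, Kazhdan and Drinfeld on arc spaces [Dr]. We do not claim that they hold étale locally.

**0.0.3. Construction.** Let $\mathfrak n\subset\widehat{\mathfrak g}$ be generated by the lowering operators. The closure $\overline S_\lambda$ of the $\mathfrak n$-orbit of $L_\lambda$ has an explicit coordinate ring, with a straightening law. From this we deduce an analogue of Weierstrass preparation: near $L_\mu$, a point of $\overline S_\lambda$ is uniquely a unipotent loop applied to a point of a zastava space.

No such explicit description of the Schubert variety is needed. It is the fiber over $L_0$ of the closure $C^\lambda$ of the orbit of the pair $(L_\lambda,L_0)$, and $C^\lambda$ again has a straightening law. On the slice, the coordinates of the first factor become the positive monopole operators, and those of the second factor become the negative ones.

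**0.0.4. Relation to earlier work.** The vertex representation goes back to Frenkel and Kac [FK]; see [MRY] for affinizations and [Zh] for its relation to Schubert varieties. Principal subspaces, their functional models and their semi-infinite limits are ideas of Feigin and Stoyanovsky [FS]; see [Ro] for arbitrary lattices at level one. Our use of a Proj of infinite type imitates Kashiwara's flag scheme [Ka].

The filtration in 2.2 is a form of the filtration of Coulomb branch algebras in [BFN1, §6]. Without framing, closely related statements are in [Do], and in [MW2], where limits of zastava algebras are constructed and related to Kac polynomials. We give a direct proof because we need a version for pairs. The recent preprint [Sh] also concerns the construction of affine Grassmannians from divisors; we have not compared it with our results and do not use it.

**0.0.5. Contents.** Section 1 recalls vertex operators, zastava spaces and Coulomb branches. Section 2 establishes the straightening law, and section 3 the preparation theorem. Theorem A is proved in section 4 and Theorem B in section 5.

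## 1. Recollections on vertex operators, zastava spaces and Coulomb branches

In 1.1 we define $\widehat{\mathfrak g}$. In 1.2 and 1.3 we write zastava spaces and Coulomb branches in the same coordinates. We work over $\mathbb C$.

### 1.1. Vertex operators

**1.1.1. The space $V$.** Let $I\neq\emptyset$ be the finite set of vertices of $Q$. Let $c_{ij}$ be the number of arrows from $i$ to $j$, and $a_{ij}=2\delta_{ij}-c_{ij}-c_{ji}$. The weight lattice $P$ has a basis $\alpha_i,\omega_i$ with
$$(\alpha_i,\alpha_j)=a_{ij},\qquad(\omega_i,\alpha_j)=\delta_{ij},\qquad(\omega_i,\omega_j)=0 .$$
The $\alpha_i$ generate $\mathbb N[I]\subset\mathbb Z[I]\subset P$, and $\nu\le\mu$ means $\mu-\nu\in\mathbb N[I]$. We write $\mathrm{ht}$ for the height on $\mathbb Z[I]$ and $\mu_i=(\mu,\alpha_i)$. Let $\epsilon:\mathbb Z[I]\times P\to\{\pm1\}$ be bimultiplicative, with $\epsilon(\alpha_i,\alpha_j)=(-1)^{c_{ij}}$ and $\epsilon(\alpha_i,\omega_j)=1$.

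Put $\mathsf F=\mathbb C[x_{i,n}:i\in I,\ n\ge1]$ and $V=\bigoplus_{\mu\in P}\mathsf Fv_\mu$. This space is bigraded by weight and degree, where $\deg x_{i,n}=n$ and $\deg v_\mu=(\mu,\mu)/2$. Define $f_i(z)=\sum_n f_{i,n}z^{-n-1}$ by
$$f_i(z)\,pv_\mu=\epsilon(\alpha_i,\mu)z^{-\mu_i}\exp\Big(\sum_nx_{i,n}z^n\Big)\exp\Big(-\sum_{j,n}a_{ij}\frac{z^{-n}}n\frac{\partial}{\partial x_{j,n}}\Big)p\;v_{\mu-\alpha_i}.$$
Let $\theta$ be the involution $x_{i,n}\mapsto-x_{i,n}$, $v_\mu\mapsto v_{-\mu}$, and put $e_{i,n}=\theta f_{i,n}\theta$. For $n>0$ put $h_{i,-n}=-nx_{i,n}$ and $h_{i,n}=-\sum_ja_{ij}\partial/\partial x_{j,n}$. Let $h_{i,0}$ act by $\mu_i$ in weight $\mu$. The standard relations [K2, Ch. 5] include
$$[h_{i,k},f_{j,n}]=-a_{ij}f_{j,k+n},\qquad[e_{i,k},f_{j,n}]=\delta_{ij}(h_{i,k+n}+k\delta_{k,-n}).\tag{1}$$
Also $f_{i,k}$ and $f_{j,n}$ commute if $a_{ij}\ge0$. The operators $e_{i,n},f_{i,n}$ have degree $-n$, and so they are locally nilpotent.

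Define translations by $t^\nu(pv_\mu)=pv_{\mu+\nu}$. Lie algebras act diagonally on tensor powers, and $t^\nu$ acts on every factor. Directly from the definition,
$$f_{i,n}v_\mu=0\ \ (n\ge\mu_i),\qquad f_{i,\mu_i-1}^{\,m}v_\mu^{\otimes m}=\pm m!\,v_{\mu-\alpha_i}^{\otimes m},\qquad t^\nu f_{i,n}t^{-\nu}=\pm f_{i,n+\nu_i}.\tag{2}$$

**1.1.2. Lie algebras.** Let $\widehat{\mathfrak g}\subset \mathrm{End}(V)$ be generated by all $e_{i,n},f_{i,n}$, and let $\mathfrak n$ be generated by all $f_{i,n}$. Using only $n\ge0$ we get $\mathfrak g_{\mathcal O}$ and $\mathfrak n_{\mathcal O}$.

**Lemma.** *There is a bigraded subalgebra $\mathfrak n_-$ with $\mathfrak n=\mathfrak n_-\oplus\mathfrak n_{\mathcal O}$, and $\mathfrak n_{\mathcal O}$ is the annihilator of $v_0$ in $\mathfrak n$.*

*Proof.* The space $V$ is a module over the lattice vertex algebra $V^0$. The vacuum is $v_0$, and $f_i(z)$ is the field of $v_{-\alpha_i}$. Let $\mathfrak L\subset V^0$ be the smallest subspace that contains all $v_{-\alpha_i}$ and is closed under $\partial$ and the products $a_{(j)}b$ for $j\ge0$. We have $(\partial a)_{(n)}=-na_{(n-1)}$, and
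$$[a_{(k)},b_{(n)}]=\sum_{j\ge0}\binom kj(a_{(j)}b)_{(k+n-j)},\qquad(a_{(j)}b)_{(n)}=\sum_{k=0}^j(-1)^k\binom jk[a_{(j-k)},b_{(n+k)}].$$
So $\mathfrak n$ is spanned by the $a_{(n)}$ with $a\in\mathfrak L$, and $\mathfrak n_{\mathcal O}$ by those with $n\ge0$. Those with $n<0$ span the subalgebra $\mathfrak n_-=\{a_{(-1)}:a\in\mathfrak L\}$. It remains to recall that $a_{(-1)}v_0=a$ and that $a_{(n)}v_0=0$ for $n\ge0$. ∎

### 1.2. Zastava spaces

**1.2.1. The principal subspace.** For $\beta\in\mathbb N[I]$ let $\mathcal H^\beta$ be the space of $I$-colored effective divisors of degree $\beta$ on $\mathbb A^1$. Let $\Lambda_\beta$ be its ring of functions, and $\Lambda_\beta^+$ the ideal of the point $\beta[0]$.

For a finite set $\Gamma$ with colors $i_r\in I$ and variables $w_r,y_r$, put $[\Gamma]=\sum_r\alpha_{i_r}$, $y_\Gamma=\prod_r y_r$, and
$$\kappa(w_\Gamma)=\prod_{r<s}(-1)^{c_{i_ri_s}}(w_r-w_s)^{a_{i_ri_s}},\qquad E(w_\Gamma)=\exp\sum_{r,n}x_{i_r,n}w_r^n,\qquad w_\Gamma^\lambda=\prod_r\epsilon(\alpha_{i_r},\lambda)w_r^{\lambda_{i_r}} .$$
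The function $\kappa$ does not depend on the ordering of $\Gamma$. For $\Gamma=\{1,\dots,N\}$, expanding in the domain $|w_1|\gg\dots\gg|w_N|$, we have
$$f_{i_1}(w_1)\cdots f_{i_N}(w_N)v_\lambda=(w_\Gamma^\lambda)^{-1}\kappa(w_\Gamma)E(w_\Gamma)v_{\lambda-[\Gamma]}.\tag{3}$$

The coefficients of $E(w_\Gamma)$ are multiples of products of power sums, and they span $\Lambda_{[\Gamma]}$. This gives embeddings $\Lambda_\beta^\vee\subset\mathsf F$, under which $E(w_\Gamma)$ is evaluation at the divisor $w_\Gamma$. These subspaces increase with $\beta$ and exhaust $\mathsf F$. Put
$$W=\bigoplus_\beta\Lambda_\beta^\vee v_{-\beta}\subset V.$$
An element $g\in\Lambda_\beta$ defines a linear coordinate $M_\beta(g)$ on $W$, and by translation on any $t^\lambda W$. The inclusion $t^{-\alpha}W\subset W$, for $\alpha\in\mathbb N[I]$, is dual to restriction along the maps $D\mapsto D+\alpha[0]$.

For a colored set $X$ consider the vector
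$$\tau(w,y)=\sum_{\Gamma\subset X}y_\Gamma\,\kappa(w_\Gamma)E(w_\Gamma)v_{-[\Gamma]}.$$
We also write $M_\beta(g)$ for the value of this coordinate on $\tau(w,y)$, namely
$$M_\beta(g)=\sum_{\Gamma\subset X,\ [\Gamma]=\beta}y_\Gamma\,\kappa(w_\Gamma)\,g(w_\Gamma).\tag{4}$$

**1.2.2. The loop Grassmannian of $Q$.** We recall [MYZ, §2.4] for the curve $\mathbb A^1$; compare [Do]. The local line bundle attached to the Cartan matrix is generated on $\mathcal H^\beta$ by $\kappa$. The sections of the induced vector bundle on $\mathcal H^\gamma$ form $\bigoplus_{\beta\le\gamma}\Lambda_\beta\otimes\Lambda_{\gamma-\beta}$, which is a quotient of $\Lambda_\gamma\otimes W^\vee$.

Let $[X]=\gamma$. Over a regular divisor the Segre embedding of $(\mathbb P^1)^X$ is $y\mapsto\tau(w,y)$, and the zastava space $Z^\gamma$ is the closure of the union of these images. So
$$Z^\gamma=\mathrm{Proj}\bigoplus_mA^\gamma_m,$$
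where $A_m^\gamma$ is the $\Lambda_\gamma$-span of the products of $m$ functions (4).

The fiber $Z^\gamma_0$ over $\gamma[0]$ is a closed subscheme of $\mathbb P(W)$. The semi-infinite space is $S(Q)=\bigcup_\gamma Z_0^\gamma$. An element $\alpha\in\mathbb N[I]$ acts on it by adding $\alpha[0]$, that is, by $t^{-\alpha}$. The loop Grassmannian is
$$\mathcal G(Q)=\mathbb Z[I]\times_{\mathbb N[I]}S(Q)=\bigcup_{\nu\in\mathbb Z[I]}t^\nu S(Q)\ \subset\ \mathbb P(V^0).$$

### 1.3. Coulomb branches

**1.3.1. Monopole operators.** Let $\lambda$ be dominant and $\gamma=\lambda-\mu\in\mathbb N[I]$. Let $\mathcal M(\lambda,\mu)$ be the Coulomb branch of $Q$ with gauge dimension vector $\gamma$ and framing $(\lambda_i)$ [BFN1]. Take $X$ with $[X]=\gamma$. For disjoint $B,C\subset X$ put
$$\psi(B,C)=\prod_{r\in B,\,s\in C}(w_s-w_r)^{c_{i_ri_s}-\delta_{i_ri_s}}.$$
The following is the only fact about Coulomb branches that we use.

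**Theorem** ([BFN2, Appendix A], [We]; see the formulation in [MW1])**.** *The ring $\mathbb C[\mathcal M(\lambda,\mu)]$ is the subalgebra of $\mathbb C(w_r,u_r:r\in X)$ generated by*
$$\sum_{[\Gamma]=\beta}g(w_\Gamma,w_{X-\Gamma})\,\psi(\Gamma,X-\Gamma)\,u_\Gamma\quad\text{and}\quad\sum_{[\Gamma]=\beta}g(w_\Gamma,w_{X-\Gamma})\,w_\Gamma^\lambda\,\psi(X-\Gamma,\Gamma)\,u_\Gamma^{-1},$$
*for $0\le\beta\le\gamma$ and $g\in\Lambda_\beta\otimes\Lambda_{\gamma-\beta}$.*

**Corollary.** *$\mathbb C[\mathcal M(\lambda,\mu)]$ is the subalgebra of $\mathbb C(w,y)$ generated by $M_\beta(g)/M_\gamma(1)$ and $M_\beta(w^\lambda g)$, for $\beta\le\gamma$ and $g\in\Lambda_\beta$.*

*Proof.* Put $y_r=u_r^{-1}\psi(X-r,r)$. Then $y_\Gamma\kappa(w_\Gamma)=\pm u_\Gamma^{-1}\psi(X-\Gamma,\Gamma)$, with a sign that depends only on $[\Gamma]$. So up to sign the two families in the theorem are $M_{\gamma-\beta}(g)/M_\gamma(1)$ and $M_\beta(w^\lambda g)$, where $g$ may depend on all variables. The ratios $M_\gamma(g)/M_\gamma(1)$ give $\Lambda_\gamma$, and $\Lambda_\gamma\cdot\Lambda_\beta=\Lambda_\beta\otimes\Lambda_{\gamma-\beta}$. ∎

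## 2. Standard monomials

In 2.1 we identify spans of products of the functions (4) with duals of cyclic $\mathfrak n$-modules. In 2.2 we straighten such products. Throughout, $\lambda$ is dominant.

### 2.1. The spaces $A_{m,m'}$

**2.1.1. Definition.** Regard (4) as a family of functions, one for each colored set $X$. Let $A_\infty$ be the ring generated by these families. It is a domain, graded by weight.

An element $F\in A_\infty$ has an expansion $\sum_\xi F_\xi(w)y^\xi$ over $\xi\in\mathbb N^X$. The coefficient $F_\xi$ depends only on the variables in the support of $\xi$. The expansion is invariant under permutations that preserve colors. We call $\xi$ an *exponent* of $F$ if $F_\xi\ne0$.

Let $A_{m,m'}\subset A_\infty$ be spanned by the products
$$M_{\beta_1}(g_1)\cdots M_{\beta_m}(g_m)\cdot M_{\beta_{m+1}}(w^\lambda g_{m+1})\cdots M_{\beta_{m+m'}}(w^\lambda g_{m+m'}).\tag{5}$$
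So $A_{m,m'}$ is a quotient of the space of polynomials of bidegree $(m,m')$ on $t^\lambda W\times W$. The quotient map is evaluation at the pair $\big(t^\lambda\tau(w,y),\ \tau(w,w^\lambda y)\big)$.

The space $A_m=A_{m,0}$ does not depend on $\lambda$. We put $A=\bigoplus_m A_m$ and $W(m)=U(\mathfrak n)v_0^{\otimes m}$.

**2.1.2. Duality.**

**Lemma.** *$A_{m,m'}$ is the graded dual of $U(\mathfrak n)(v_\lambda^{\otimes m}\otimes v_0^{\otimes m'})$. In particular $A_m=W(m)^\vee$.*

*Proof.* View a polynomial $F$ of bidegree $(m,m')$ as a functional on tensors that are symmetric in each of the two groups of factors. Let $X=\{1,\dots,N\}$. By (3), the coefficient of $y_X$ in the image of $F$ expands to
$$w_X^\lambda\,\big\langle F,\ f_{i_1}(w_1)\cdots f_{i_N}(w_N)(v_\lambda^{\otimes m}\otimes v_0^{\otimes m'})\big\rangle .$$
So $F$ annihilates the module if and only if all its multilinear coefficients vanish.

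These coefficients determine the others. Indeed, $\kappa$ vanishes when two variables of the same color coincide. So if we replace each $r$ by $\xi_r$ copies with the same $w_r$, then $\tau$ depends only on the sums of the corresponding $y$'s. The multilinear coefficient then specializes to $F_\xi\prod_r\xi_r!$. ∎

### 2.2. Straightening

**2.2.1. Shapes.** A *shape* is a sequence $\mathbf b=(\beta_1\ge\beta_2\ge\cdots)$ in $\mathbb N[I]$ that is eventually zero. For shapes with the same sum, write $\mathbf b\preceq\mathbf b'$ if $\beta_1+\dots+\beta_k\le\beta'_1+\dots+\beta'_k$ for all $k$.

The shape of $\xi$ is given by $\beta_k=[\Gamma_k]$, where $\Gamma_k=\{r:\xi_r\ge k\}$. Thus
$$\beta_1+\dots+\beta_k=\sum_r\min(\xi_r,k)\,\alpha_{i_r}.\tag{6}$$
Put $\kappa_\xi=\prod_k\kappa(w_{\Gamma_k})$. Its order along $w_r=w_s$ is $a_{i_ri_s}\min(\xi_r,\xi_s)$.

Let $\mathcal H^{\mathbf b}\subset\prod_k\mathcal H^{\beta_k}$ be the closed subscheme of flags $D_1\ge D_2\ge\cdots$. Its ring of functions is $\Lambda_{\mathbf b}=\bigotimes_k\Lambda_{\beta_k-\beta_{k+1}}$.

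A *standard monomial* of shape $\mathbf b$ is a linear combination of products (5) with fixed $\beta_1\ge\dots\ge\beta_{m+m'}$. We denote it by $M_{\mathbf b}(G)$, where $G\in\bigotimes_k\Lambda_{\beta_k}$. By (6), all its exponents have shape $\succeq\mathbf b$. An exponent $\xi$ of shape $\mathbf b$ arises only from the nested sets $\Gamma_k$, and its coefficient is
$$\kappa_\xi\cdot\prod_{k>m}w^\lambda_{\Gamma_k}\cdot G|_{\mathcal H^{\mathbf b}}.\tag{7}$$

**2.2.2. Leading coefficients.**

**Lemma.** *Let $F\in A_\infty$, and let the shape $\mathbf b$ of $\xi$ be minimal among the shapes of exponents of $F$. Then $F_\xi\in\kappa_\xi\Lambda_{\mathbf b}$.*

*Proof.* The function $F_\xi/\kappa_\xi$ is invariant under the stabilizer of $\xi$. We must show that it has no pole along $w_r=w_s$. Put $\ell=\min(\xi_r,\xi_s)$.

Suppose that $r$ and $s$ have different colors. In any term of a product of functions (4) that contributes to $y^\xi$, at most $\ell$ factors contain both $y_r$ and $y_s$. Since $a_{i_ri_s}\le0$, the order of $F_\xi$ is at least $a_{i_ri_s}\ell$.

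Suppose that they have the same color. Put $u=w_r-w_s$, and let $\mathcal O\subset\mathbb C(w)$ be the local ring of the divisor $u=0$. Put $p=y_r+y_s$ and $q=uy_s$.

In (4), the coefficient of a monomial in the other $y$'s has one of three forms:

- an element of $\mathcal O$;
- $\varphi_ry_r+\varphi_sy_s$, with $\varphi_r,\varphi_s\in\mathcal O$ congruent modulo $u$;
- an $\mathcal O$-multiple of $u^2y_ry_s=q(up-q)$.

All of these lie in $\mathcal O[p,q]$.

Let $G$ be the sum of the terms $F_{\xi'}y_r^{\xi'_r}y_s^{\xi'_s}$, where $\xi'$ agrees with $\xi$ outside $\{r,s\}$ and $\xi'_r+\xi'_s=\xi_r+\xi_s$. Then $G\in\mathcal O[p,q]$. If $\min(\xi'_r,\xi'_s)<\ell$, then by (6) the shape of $\xi'$ is $\prec\mathbf b$, so $F_{\xi'}=0$. Hence $G$ is divisible over $\mathbb C(w)$ by $(q(up-q))^\ell$. Up to sign this polynomial is monic in $q$, so the quotient lies in $\mathcal O[p,q]$. Therefore $F_\xi\in u^{2\ell}\mathcal O$. ∎

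**2.2.3. The straightening law.**

**Proposition.** *An element $F\in A_\infty$ lies in $A_{m,m'}$ if and only if, for all its exponents $\xi$ and all $r$,*
$$\xi_r\le m+m'\qquad\text{and}\qquad\mathrm{ord}_{w_r=0}F_\xi\ \ge\ \lambda_{i_r}(\xi_r-m).$$
*In that case $F$ is a sum of standard monomials, and the shape of each is $\succeq$ the shape of some exponent of $F$.*

*Proof.* The products (5) satisfy the conditions, because at least $\xi_r-m$ occurrences of $y_r$ come from the last $m'$ factors.

Conversely, let $F$ satisfy the conditions, and let $\mathbf b$ be a minimal shape of an exponent. By lemma 2.2.2 and the second condition, the corresponding coefficient has the form (7) for some function on $\mathcal H^{\mathbf b}$. Extend that function to some $G$, and subtract $M_{\mathbf b}(G)$. This removes the shape $\mathbf b$ and introduces only larger ones. There are finitely many shapes with a given sum, so the process ends. ∎

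*Remark.* Both proofs apply without change to $A^\gamma_m$, with $m'=0$ and with coefficients in $\Lambda_\gamma$. Here $\Lambda_{\mathbf b}$ is replaced by the ring $\Lambda_{\gamma-\beta_1}\otimes\Lambda_{\mathbf b}$ of functions on flags $D_0\ge D_1\ge\cdots$ with $D_0\in\mathcal H^\gamma$. So $A_m^\gamma$ has a finite filtration whose quotients are these rings, and they are free over $\Lambda_\gamma$.

**2.2.4. Consequences.** Let $\mathcal N_\beta\subset A_2$ be spanned by the products $M_{\beta_1}(g_1)M_{\beta_2}(g_2)$ with $\beta_1>\beta>\beta_2$.

**Corollary.** *(a) If $\beta$ and $\beta'$ are incomparable, then $M_\beta(g)M_{\beta'}(g')\in\mathcal N_\beta$.*

*(b) If $\beta'\ge\beta$ and $G$ vanishes on $\mathcal H^{(\beta',\beta)}$, then $M_{(\beta',\beta)}(G)\in\mathcal N_\beta$. In particular*
$$M_\beta(g)M_\beta(g')-M_\beta(gg')M_\beta(1)\in\mathcal N_\beta.$$

*(c) Let $m\ge1$. If $F\in A_{m,m'}$ vanishes for a set $X$ with $[X]=\gamma$, then $F$ is a sum of products (5) with $\beta_1\not\le\gamma$.*

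*(d) For $\alpha\in\mathbb N[I]$ one has $W(m)\cap(t^{-\alpha}W)^{\otimes m}=t^{-\alpha}W(m)$.*

*Proof.* In (a) every exponent has $\beta_1\ge\beta$ and $\beta_1\ge\beta'$. In (b) every exponent has $\beta_1>\beta'$, by (7). In (c) every exponent has $\beta_1\not\le\gamma$. These conditions persist for larger shapes, so (a), (b) and (c) follow from proposition 2.2.3.

(d) By (2) we have $t^{-\alpha}W(m)\subset W(m)$. Let $\iota:A\to A$ be dual to the map $t^{-\alpha}$. It sends $M_\beta(g)$ to $M_{\beta-\alpha}(g(\alpha[0]+\cdot))$ if $\beta\ge\alpha$, and to zero otherwise. Let $\mathcal K$ be the ideal generated by the kernel of $\iota$ in $A_1$. By duality we must show that $\ker\iota=\mathcal K$.

Let $F\in A_m$ with $\iota F=0$. Modulo $\mathcal K$, write $F=\sum M_{\mathbf b}(G_{\mathbf b})$ with $\beta_m\ge\alpha$ in each term. Take a minimal $\mathbf b$ in this sum. Applying (7) to $\iota F$ shows that $G_{\mathbf b}$ vanishes on the scheme-theoretic intersection
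$$\mathcal H^{\mathbf b}\cap\prod_{k\le m}\big(\alpha[0]+\mathcal H^{\beta_k-\alpha}\big).$$
So $G_{\mathbf b}=G'+G''$, where $G'$ vanishes on the first subscheme and $G''$ on the second. Then $M_{\mathbf b}(G'')\in\mathcal K$, and $M_{\mathbf b}(G')$ is a sum of standard monomials of larger shapes. Repeating this step gives $F\in\mathcal K$. ∎

## 3. Semi-infinite varieties

In 3.1 we define the closures of semi-infinite orbits and compute their tangent spaces. In 3.2 we prove the preparation theorem.

### 3.1. The schemes $\overline S_\lambda$

**3.1.1. Completions.** Let $B$ be a bigraded space with finite dimensional pieces, and $R$ a $\mathbb C$-algebra. We write $\widehat B_R$ for the product of the pieces, each tensored with $R$.

Let $\overline S_\lambda$ be $\mathrm{Proj}\,A$, with the $M_\beta(g)$ viewed as coordinates on $t^\lambda W$. Zariski locally, an $R$-point is a vector $\tau\in t^\lambda\widehat W_R$, up to a unit, such that its coordinates generate $R$ and
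$$\tau^{\otimes m}\in t^\lambda\widehat{W(m)}_R\quad\text{for all }m.$$
By (2), $L_\mu\in\overline S_\lambda$ for all $\mu\le\lambda$.

Consider formal sums of homogeneous elements of $\mathfrak n\otimes R$ in which, for each weight, the degrees are bounded below. Their exponentials form a group $N(R)$. It acts on $t^\lambda\widehat W_R$, and each coordinate of the image of a vector is a finite combination of the coordinates of that vector. Since $(\exp(b)\tau)^{\otimes m}=\exp(b)\,\tau^{\otimes m}$, the group $N$ preserves $\overline S_\lambda$ and acts on $\mathcal O(1)$.

Let $N_-$ and $N_{\mathcal O}$ be the subgroups given by $\mathfrak n_-$ and $\mathfrak n_{\mathcal O}$. Since $\mathfrak n_-$ embeds into $V$, the group $N_-$ is the spectrum of a polynomial ring in countably many variables.

**3.1.2. A PBW argument.** Let $\lambda$ be dominant. The $e_{i,n}$ with $n\ge0$ kill $v_\lambda$, so by (1)
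$$D(m,\lambda)=U(\mathfrak n_{\mathcal O})v_\lambda^{\otimes m}.$$

**Lemma.** *Let $\omega\in U(\mathfrak n)(v_\lambda^{\otimes m}\otimes v_0^{\otimes m'})$ have weight $m\lambda-\beta$, with $\mathrm{ht}\,\beta\le m'$. Suppose that in each nonzero component of $\omega$, at most $k$ of the last $m'$ factors have nonzero weight. Then*
$$\omega\in U_{\le k}(\mathfrak n_-)\big(D(m,\lambda)\otimes v_0^{\otimes m'}\big),$$
*where $U_{\le k}$ is the PBW filtration.*

*Proof.* We have $U(\mathfrak n)=U(\mathfrak n_-)U(\mathfrak n_{\mathcal O})$ and $\mathfrak n_{\mathcal O}v_0=0$. So $\omega=\sum_j u_j(d_j\otimes v_0^{\otimes m'})$, where the $u_j$ are distinct PBW monomials in $\mathfrak n_-$ and $0\neq d_j\in D(m,\lambda)$. Let $l\le m'$ be the largest length of a $u_j$.

Consider the component in which exactly the first $l$ of the last $m'$ factors have nonzero weight. It equals $\sum d_j\otimes\sigma(u_j)\otimes v_0^{\otimes(m'-l)}$, summed over the $u_j$ of length $l$. Here $\sigma(b_1\cdots b_l)$ is the symmetrization of $b_1v_0\otimes\dots\otimes b_lv_0$. By lemma 1.1.2 the tensors $\sigma(u_j)$ are linearly independent. So this component is nonzero, and $l\le k$. ∎

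**3.1.3. Tangent spaces.** Call $v$ *tangent* at $L_\mu$ if $v_\mu+\varepsilon v$ is a point over $\mathbb C[\varepsilon]/\varepsilon^2$. The equations of $\overline S_\lambda$ are homogeneous, so this can be tested on the bigraded components of $v$.

**Lemma.** *Let $\mu\le\lambda$, and let $v$ be homogeneous of weight $\nu\not\ge\mu$. Then $v$ is tangent to $\overline S_\lambda$ at $L_\mu$ if and only if $v\in\mathfrak nv_\mu$.*

*Proof.* Vectors in $\mathfrak nv_\mu$ are tangent. For the converse, translate so that $\lambda=0$, and write $\mu=-\alpha$ and $\nu=-\beta$.

A product of two coordinates that both vanish at $v_{-\alpha}$ has zero differential there. This applies to all elements of $\mathcal N_\alpha$. If $\alpha$ and $\beta$ are incomparable, differentiating $M_\alpha(1)M_\beta(g)\in\mathcal N_\alpha$ gives $v=0$.

Now let $\beta>\alpha$. Suppose that $g\in\Lambda_\beta$ vanishes on $\alpha[0]+\mathcal H^{\beta-\alpha}$. Then $g\otimes1$ vanishes on $\mathcal H^{(\beta,\alpha)}\cap(\mathcal H^\beta\times\{\alpha[0]\})$. So $g\otimes1=G'+G''$, where $G'$ vanishes on $\mathcal H^{(\beta,\alpha)}$ and $G''\in\Lambda_\beta\otimes\Lambda_\alpha^+$.

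By corollary 2.2.4(b), both $M_{(\beta,\alpha)}(G')$ and $M_{(\beta,\alpha)}(G'')$ have zero differential at $v_{-\alpha}$. Hence $M_\beta(g)$ vanishes on $v$. This means that $v\in t^{-\alpha}W$.

By corollary 2.2.4(d), the vector $v'=t^\alpha v$ is then tangent to $\overline S_0$ at $L_0$. So for all $m'$
$$\sum_k v_0^{\otimes(k-1)}\otimes v'\otimes v_0^{\otimes(m'-k)}\in W(m').$$
Lemma 3.1.2, with $m=0$ and $k=1$, gives $v'\in\mathfrak nv_0$. Finally, $t^{-\alpha}$ normalizes $\mathfrak n$. ∎

### 3.2. Preparation

**3.2.1. Notation.** For $\mu\le\lambda$ let $\mathcal Z^\lambda_\mu\subset\overline S_\lambda$ be the affine locally closed subscheme of vectors $\zeta$ such that

- the coefficient of $v_\mu$ is $1$, and
- $\zeta_\nu=0$ unless $\nu\ge\mu$.

Now let $\mu$ be dominant. The annihilator of $v_\mu$ in $\mathfrak n$ is $t^\mu\mathfrak n_{\mathcal O}t^{-\mu}$. By (2) it lies in $\mathfrak n_{\mathcal O}$. Choose a bigraded complement $\mathfrak a$ to it in $\mathfrak n_{\mathcal O}$. Then
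$$\mathfrak a\oplus\mathfrak n_-\longrightarrow\mathfrak nv_\mu,\qquad(a,b)\mapsto(a+b)v_\mu\tag{8}$$
is a bigraded isomorphism. In particular the degrees in each weight space of $\mathfrak a$ are bounded below. For $a\in\widehat{\mathfrak a}_R$ and $b\in(\widehat{\mathfrak n_-})_R$ put $\mathsf n(a,b)=\exp(a)\exp(b)$.

A *test ring* is a local $\mathbb C$-algebra with residue field $\mathbb C$ and nilpotent maximal ideal $\mathfrak m$. As in [Dr], formal neighborhoods are functors on test rings. A *formal disc* is the formal neighborhood of a point in an affine space of at most countable dimension.

**3.2.2. The preparation theorem.**

**Theorem.** *Let $\mu\le\lambda$, with $\mu$ dominant.*

*(a) Let $R$ be any $\mathbb C$-algebra. Suppose that $\tau\in\overline S_\lambda(R)$ is the sum of $v_\mu$ and terms of weights $\nu$ with $\mathrm{ht}(\mu-\nu)>0$. Then $\tau=\mathsf n(a,b)v_\mu$ for a unique pair $(a,b)$.*

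*(b) Let $R$ be a test ring, and let $\tau\in\overline S_\lambda(R)$ lift the $\mathbb C$-point $\mathsf n(a_0,b_0)v_\mu$. Then there is a unique lift $(a,b,\zeta)$ of $(a_0,b_0,v_\mu)$ such that $\zeta\in\mathcal Z^\lambda_\mu(R)$ and $\tau=\mathsf n(a,b)\zeta$ up to a unit.*

*Proof.* (a) Call $\mathrm{ht}(\mu-\nu)$ the depth of $\nu$. Suppose that $(a,b)$ has been determined in heights less than $k$, so that $\zeta=\mathsf n(a,b)^{-1}\tau$ is the sum of $v_\mu$ and terms of depth at least $k$.

Let $\nu$ have depth $k$. Take an equation of $\overline S_\lambda$ of degree $m$ and weight $(m-1)\mu+\nu$. Its value on $\zeta$ is its differential at $v_\mu$, applied to $\zeta_\nu$. So $\zeta_\nu$ is tangent at $L_\mu$. By lemma 3.1.3 and (8), the depth $k$ part of $\zeta$ is $(a'+b')v_\mu$ for a unique pair $(a',b')$ of height $k$.

Adding a pair $(a',b')$ of height $k$ to $(a,b)$ changes $\zeta$ by $-(a'+b')v_\mu$, modulo terms of larger depth. So exactly one choice removes the depth $k$ part.

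(b) We use induction on the order of nilpotence of $\mathfrak m$. The case $R=\mathbb C$ is trivial. Otherwise let $J$ be the last nonzero power of $\mathfrak m$. Lift the unique solution $(a,b)$ over $R/J$ to $R$. Let $\zeta$ be $\mathsf n(a,b)^{-1}\tau$, scaled so that the coefficient of $v_\mu$ is $1$. Then $\zeta\equiv v_\mu$ modulo $\mathfrak m$, and $\zeta_\nu$ has coefficients in $J$ for all $\nu\not\ge\mu$.

Take such a $\nu$, and an equation of degree $m$ and weight $(m-1)\mu+\nu$. Each of its monomials contains a coordinate whose weight is not $\ge\mu$. The value of that coordinate lies in $J$. Since $\mathfrak mJ=0$, the other factors can be replaced by their values at $v_\mu$. So $\zeta_\nu$ is a tangent vector with coefficients in $J$. By lemma 3.1.3, the sum $\sum_{\nu\not\ge\mu}\zeta_\nu$ lies in the completion of $\mathfrak nv_\mu\otimes J$.

Change the lift by a pair $(a',b')$ with coefficients in $J$. This multiplies $\mathsf n(a,b)$ on the right by $\exp\Phi(a',b')$, where
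$$\Phi(a',b')=e^{-\mathrm{ad}\,b_0}\,\frac{1-e^{-\mathrm{ad}\,a_0}}{\mathrm{ad}\,a_0}\,a'+\frac{1-e^{-\mathrm{ad}\,b_0}}{\mathrm{ad}\,b_0}\,b' .$$
So $\zeta$ changes by $-\Phi(a',b')v_\mu$. The map $(a',b')\mapsto\Phi(a',b')v_\mu$ differs from (8) only by terms of larger depth. It is therefore a bijection onto the completion of $\mathfrak nv_\mu\otimes J$. Hence exactly one lift gives $\zeta\in\mathcal Z^\lambda_\mu(R)$. ∎

**Corollary.** *Let $S_0\subset\overline S_0$ be the open set where the coefficient of $v_0$ is invertible. Then $\mathsf n\mapsto\mathsf n^{-1}v_0$ is an isomorphism $N_-\to S_0$. In particular $A_\infty=\mathbb C[S_0]$ is a polynomial ring.*

*Proof.* Apply (a) with $\lambda=\mu=0$, where $\mathfrak a=0$. Since $M_0(1)=1$ in $A_\infty$, the ring of functions on $S_0$ is $\bigcup_m A_m=A_\infty$. ∎

## 4. Schubert varieties and their slices

In 4.1 we realize $\mathrm{Gr}^\lambda$ as a fiber of an explicit correspondence, and prove parts (a) and (b) of Theorem A. In 4.2 we find the Coulomb branches. Throughout, $\lambda$ is dominant.

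### 4.1. Schubert varieties

**4.1.1. Definition and fixed points.** A polynomial of degree $m$ annihilates $D(m,\lambda)$ if and only if it vanishes on $\exp(b)v_\lambda$ for all $b\in\mathfrak n_{\mathcal O}$. Hence $\bigoplus_m D(m,\lambda)^\vee$ is a quotient of $A$ and a domain. So $\mathrm{Gr}^\lambda\subset\overline S_\lambda$ is an integral closed subscheme, the closure of the orbit $N_{\mathcal O}L_\lambda$. Its points are given by the conditions $\tau^{\otimes m}\in\widehat{D(m,\lambda)}_R$, and it is stable under $N_{\mathcal O}$.

The generators of $\mathfrak n_{\mathcal O}$ do not raise the degree. So the weight spaces of $D(m,\lambda)$ are finite dimensional.

The elements $\tilde s_i=\exp(f_{i,0})\exp(-e_{i,0})\exp(f_{i,0})$ preserve each $D(m,\lambda)$. They keep the degree and act on weights by simple reflections. So they act on $\mathrm{Gr}^\lambda$, and $\tilde s_iL_\mu=L_{s_i\mu}$.

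Let $P(\lambda)$ be the set of weights of the irreducible $\mathfrak g$-module with highest weight $\lambda$.

**Proposition.** *$L_\mu\in\mathrm{Gr}^\lambda$ if and only if $\mu\in P(\lambda)$. For dominant $\mu$ this is equivalent to $\mathrm{Gr}^\mu\subset\mathrm{Gr}^\lambda$.*

*Proof.* Let $\Pi$ be the set of $\mu$ such that $v_\mu^{\otimes m}\in D(m,\lambda)$ for all $m$. It contains $\lambda$, is bounded above by $\lambda$, and is invariant under the Weyl group. If $\mu\in\Pi$ and $\mu_i>0$, then $\mu-\alpha_i\in\Pi$ by (2). So together with $\mu$, the set $\Pi$ contains the whole $\alpha_i$-string between $\mu$ and $s_i\mu$.

Any $\mu\ne\lambda$ in $P(\lambda)$ lies on such a string of a higher weight in $P(\lambda)$. By induction $P(\lambda)\subset\Pi$.

Conversely, let $\mu\in\Pi$. We may assume that $\mu$ is dominant. Suppose that $\lambda_j=0$ for all $j$ in some connected component of the support of $\lambda-\mu$. For these $j$ and $n\ge0$, the operators $f_{j,n}$ kill $v_\lambda$ and commute with the generators from the other components. Then $D(1,\lambda)_\mu=0$, a contradiction. So every component meets the support of $\lambda$. For a dominant $\mu\le\lambda$ this is the criterion for $\mu\in P(\lambda)$ [K1, Proposition 11.2].

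The last claim holds because $v_\mu^{\otimes m}$ generates $D(m,\mu)$. ∎

**4.1.2. The correspondence $C^\lambda$.** Let $C^\lambda\subset\overline S_\lambda\times\overline S_0$ be the closed subscheme with bihomogeneous coordinate ring $\bigoplus A_{m,m'}$. By lemma 2.1.2, a pair $(\zeta,\eta)$ lies in $C^\lambda$ if and only if each $\zeta^{\otimes m}\otimes\eta^{\otimes m'}$ lies in the completion of $U(\mathfrak n)(v_\lambda^{\otimes m}\otimes v_0^{\otimes m'})$. So $C^\lambda$ is stable under the diagonal action of $N$. Let $C^\lambda_\circ$ be its open part over $S_0$.

**Proposition.** *The map $(\mathsf n,\zeta)\mapsto(\zeta,\mathsf n^{-1}v_0)$ is an isomorphism of schemes*
$$\{(\mathsf n,\zeta)\in N_-\times\overline S_\lambda:\ \mathsf n\zeta\in\mathrm{Gr}^\lambda\}\ \longrightarrow\ C^\lambda_\circ .$$
*In particular $C^\lambda_\circ\cong N_-\times\mathrm{Gr}^\lambda$.*

*Proof.* By corollary 3.2.2 and $N$-invariance, it suffices to show that $(\tau,v_0)\in C^\lambda(R)$ if and only if $\tau\in\mathrm{Gr}^\lambda(R)$.

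Since $\mathfrak n_{\mathcal O}v_0=0$, we have $D(m,\lambda)\otimes v_0^{\otimes m'}\subset U(\mathfrak n)(v_\lambda^{\otimes m}\otimes v_0^{\otimes m'})$. This gives the "if" part. For the converse, apply lemma 3.1.2 with $k=0$ to each homogeneous component of $\tau^{\otimes m}\otimes v_0^{\otimes m'}$, taking $m'$ large for that component. ∎

**4.1.3. Normality and sections.**

**Theorem.** *$\mathrm{Gr}^\lambda$ is normal, and $H^0(\mathrm{Gr}^\lambda,\mathcal O(m))=D(m,\lambda)^\vee$ for $m\ge0$.*

*Proof.* We have $C^\lambda_\circ=\mathrm{Proj}\bigoplus_mA_{m,\infty}$, where $A_{m,\infty}=\bigcup_{m'}A_{m,m'}$.

For $F\in A_\infty$ take $X$ large and $r\in X$ of color $i$. Let $\mathrm{val}_i(F)$ be the order of $F$ along $w_r=0$ after the substitution $y_r\mapsto w_r^{-\lambda_i}y_r$. This is a valuation on $A_\infty$. By proposition 2.2.3,
$$A_{m,\infty}=\{F\in A_\infty:\ \mathrm{val}_i(F)\ge-m\lambda_i\ \text{ for all }i\}.$$
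So $\bigoplus_m A_{m,\infty}s^m$ is the intersection of the polynomial ring $A_\infty[s]$ with finitely many valuation rings. It is therefore integrally closed. Thus $N_-\times\mathrm{Gr}^\lambda$ is normal, and so is $\mathrm{Gr}^\lambda$.

Take a section of $\mathcal O(m)$ on $C_\circ^\lambda$. On the chart $M_0(1)\ne0$ it is an element $F\in A_\infty$. Regularity on the chart $M_{\alpha_i}(1)\ne0$ means that $F\cdot M_{\alpha_i}(1)^k\in A_{m+k,\infty}$ for some $k$. Since $\mathrm{val}_iM_{\alpha_i}(1)=-\lambda_i$, we get $\mathrm{val}_i(F)\ge-m\lambda_i$. So $F\in A_{m,\infty}$.

A section on $\mathrm{Gr}^\lambda$ extends to $C^\lambda_\circ$ by $N_-$-equivariance. It is therefore the restriction of an element of $A_{m,\infty}$ to the fiber $\eta=v_0$, and so it comes from $D(m,\lambda)^\vee$. The map from $D(m,\lambda)^\vee$ to sections is injective because the coordinate ring is a domain. ∎

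### 4.2. Slices

**4.2.1. Coulomb branches as fiber products.**

**Theorem.** *For every $\mu\le\lambda$, dominant or not, there is an isomorphism of schemes*
$$\mathcal M(\lambda,\mu)\ \cong\ \{(\mathsf n,\zeta)\in N_-\times\mathcal Z^\lambda_\mu:\ \mathsf n\zeta\in\mathrm{Gr}^\lambda\}.$$

*Proof.* By proposition 4.1.2, the right hand side is $C^\lambda\cap(\mathcal Z^\lambda_\mu\times S_0)$. Put $\gamma=\lambda-\mu$. The ring of functions on this intersection is obtained from $\bigoplus A_{m,m'}$ in two steps. First we divide by the ideal $\mathcal K$ generated by the coordinates $M_\beta(g)$ of the first factor with $\beta\not\le\gamma$. Then we invert the coordinate $M_\gamma(1)$ of the first factor and the coordinate $M_0(1)$ of the second, and take bidegree zero.

Fix $X$ with $[X]=\gamma$. By corollary 2.2.4(c), for $m\ge1$ the kernel of the evaluation map $A_{m,m'}\to\mathbb C(w)[y]$ is exactly $\mathcal K_{m,m'}$. So our ring is the subring of $\mathbb C(w,y)$ generated by the $M_\beta(g)/M_\gamma(1)$ and the $M_\beta(w^\lambda g)$. By corollary 1.3.1 this is $\mathbb C[\mathcal M(\lambda,\mu)]$. ∎

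We define $\phi:\mathcal M(\lambda,\mu)\to\mathrm{Gr}^\lambda$ by $\phi(\mathsf n,\zeta)=\mathsf n\zeta$. It is equivariant for the torus of the bigrading. If $\mu\in P(\lambda)$, then $o=(1,v_\mu)$ is a fixed point of $\mathcal M(\lambda,\mu)$, and $\phi(o)=L_\mu$.

**4.2.2. Transversality.**

**Theorem.** *Let $\mu\le\lambda$ be dominant, and let $\tau_0=\mathsf n(a_0,b_0)v_\mu$ be a $\mathbb C$-point of $\mathrm{Gr}^\lambda$. Then $p_0=(\exp b_0,v_\mu)$ lies in $\mathcal M(\lambda,\mu)$. The map $(a,p)\mapsto\exp(a)\phi(p)$ is an isomorphism*
$$(\widehat{\mathfrak a})^\wedge_{a_0}\times\mathcal M(\lambda,\mu)^\wedge_{p_0}\ \longrightarrow\ (\mathrm{Gr}^\lambda)^\wedge_{\tau_0}.$$

*Proof.* By theorem 3.2.2(b), a lift of $\tau_0$ to $\overline S_\lambda(R)$ is uniquely of the form $\exp(a)\exp(b)\zeta$. The element $\exp(a)\in N_{\mathcal O}(R)$ preserves $\mathrm{Gr}^\lambda$. So the lift lies in $\mathrm{Gr}^\lambda$ if and only if $\exp(b)\zeta$ does. By theorem 4.2.1 this means that $(\exp b,\zeta)\in\mathcal M(\lambda,\mu)(R)$. The case $R=\mathbb C$ gives the claim about $p_0$. ∎

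*Proof of Theorem A(c).* Take $a_0=b_0=0$. Since $\mathcal M(\mu,\mu)$ is a point, the theorem for $\lambda=\mu$ identifies $(\widehat{\mathfrak a})^\wedge_0$ with $(\mathrm{Gr}^\mu)^\wedge_{L_\mu}$. The theorem for $\lambda$ then gives the decomposition. ∎

*Proof of Theorem A(d).* Grade $V$ by $2\deg-(\mu,\mathrm{weight})$, and give $\mathbb C[\mathcal M(\lambda,\mu)]$ the induced grading. Both generators $M_{\gamma-\beta}(g)/M_\gamma(1)$ and $M_\beta(w^\lambda g)$ then have degree $(\mu+\beta,\beta)+2\deg g$. Under our assumption $\mathcal M(\lambda,\mu)$ is therefore a cone with vertex $o$.

The coefficient of $v_\mu$ in $\mathsf n\zeta$ is a function of degree zero, so it equals $1$. Hence $\phi$ maps into an affine chart of $\mathrm{Gr}^\lambda$. By part (c), the map $\phi$ is injective on the tangent space at $o$. By the graded Nakayama lemma, it is a closed embedding into that chart. ∎

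*Remark.* The size of the disc can be computed, although we do not need it. By 2.2.3, the ring $A_\infty$ has a filtration with quotients $\Lambda_{\mathbf b}$, shifted in degree by $\frac12\sum_k(\beta_k,\beta_k)$. As observed in [MW2], the resulting Hilbert series is the sum in Hua's formula [Hu] for the Kac polynomials $\mathsf A_\beta(q)$. Since $A_\infty=\mathbb C[N_-]$, the space $(\mathfrak n_-)_{-\beta}$ has character $q\mathsf A_\beta(q^{-1})/(1-q)$. Then (8) gives
$$\dim\mathfrak a_{-\beta}=(\mu,\beta)\,\mathsf A_\beta(1).$$
In finite type these numbers add up to the familiar dimension $(\mu,2\rho)$. In general $\mathsf A_\beta(1)$ takes the place of the root multiplicity.

**4.2.3. Arbitrary points.** Theorem A(e) follows from theorem 4.2.2 and the next lemma.

**Lemma.** *Every $\mathbb C$-point of $\mathrm{Gr}^\lambda$ can be moved by the $\tilde s_i$ to a point $\mathsf n(a_0,b_0)v_\mu$ with $\mu$ dominant.*

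*Proof.* Among the translates $\tau$ of the point, and the weights $\mu=\lambda-\beta$ with $\tau_\mu\neq0$, choose a pair with $\mathrm{ht}\,\beta$ minimal. Then $\mu$ is dominant, since otherwise some $\tilde s_i$ would decrease the height.

By minimality, all elements of $\mathcal N_\beta$ vanish at $\tau$. By corollary 2.2.4(a), $\tau$ has no other component of the same height.

By corollary 2.2.4(b), the nonzero functional $l(g)=M_\beta(g)(\tau)$ satisfies $l(g)l(g')=l(gg')l(1)$. So it is a multiple of a character of $\Lambda_\beta$. It vanishes in large degrees, because $D(1,\lambda)_\mu$ is finite dimensional. So the character is evaluation at $\beta[0]$, which means that $\tau_\mu\in\mathbb Cv_\mu$. Now theorem 3.2.2(a) applies. ∎

## 5. The loop Grassmannian $\mathcal G(Q)$ and the affinization

In 5.1 we show that $\mathcal G(Q)$ consists of the finite vectors in the schemes $\overline S_\nu$, and deduce the action of $\widehat{\mathfrak g}$. In 5.2 we prove the rest of Theorem B.

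### 5.1. Equations of $\mathcal G(Q)$

**5.1.1. The semi-infinite space.**

**Lemma.** *$S(Q)=\overline S_0\cap\mathbb P(W)$ as ind-schemes.*

*Proof.* Let $\mathcal K^\gamma\subset A$ be the ideal generated by the $M_\beta(g)$ such that $g$ vanishes on the subscheme $\{D\le\gamma[0]\}\subset\mathcal H^\beta$. There is a surjection
$$A_m/\mathcal K^\gamma_m\longrightarrow A^\gamma_m/\Lambda_\gamma^+A_m^\gamma .$$
By remark 2.2.3, the dimension of the target is the sum over $\mathbf b$ of the lengths of the finite schemes $\{\gamma[0]\ge D_1\ge\dots\ge D_m\}$. By proposition 2.2.3, the dimension of the source is at most the same sum. So the map is an isomorphism.

Thus $Z_0^\gamma$ is the intersection of $\overline S_0$ with the projective space of a finite dimensional subspace of $W$. These subspaces exhaust $W$, because a monic polynomial with nilpotent lower coefficients divides a power of $z$. ∎

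**5.1.2. Vacuum modules.**

**Proposition.** *$V(m)=\bigcup_{\nu\in\mathbb Z[I]}t^\nu W(m)$, and $V(m)\cap(t^\nu W)^{\otimes m}=t^\nu W(m)$.*

*Proof.* By (2), the spaces $t^\nu W(m)=U(\mathfrak n)v_\nu^{\otimes m}$ increase with $\nu$. By (2) and its image under $\theta$, they lie in $V(m)$. We show that their union $U$ is stable under $\widehat{\mathfrak g}$.

Take $X$ with $n$ elements, all of color $i$. By lemma 2.1.2 the coefficients of $\tau(w,y)^{\otimes m}$ lie in $W(m)$. Up to a scalar, the component of lowest weight is
$$\exp\Big(\sum_kx_{i,k}\,p_k(w)\Big)v_{-n\alpha_i}^{\otimes m},$$
where the $p_k$ are the power sums and $x_{i,k}$ acts diagonally. Since $p_1,\dots,p_n$ are algebraically independent, $x_{i,n}v_{-n\alpha_i}^{\otimes m}\in W(m)$.

By translation, $h_{i,-n}v_\nu^{\otimes m}\in U$ for all $\nu$ and all $n>0$. For $n\ge0$ the vector $v_\nu^{\otimes m}$ is an eigenvector of $h_{i,n}$. The $h_{i,n}$ normalize $\mathfrak n$, so they preserve $U$.

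Now fix $e_{i,n}$. Any vector in $U$ can be written as $uv_\nu^{\otimes m}$, with $u\in U(\mathfrak n)$ and $\nu_i\ge-n$. Then $e_{i,n}v_\nu=0$. By (1), the commutator $[e_{i,n},u]$ is a polynomial in the $f$'s and $h$'s. So $e_{i,n}$ preserves $U$, and $U=V(m)$.

The second claim follows from corollary 2.2.4(d). ∎

*Proof of Theorem B(a).* Any $\tau\in V^0\otimes R$ lies in some $t^\nu W\otimes R$. By the proposition and lemma 5.1.1, the conditions $\tau^{\otimes m}\in V(m)\otimes R$ are then equivalent to $\tau\in t^\nu S(Q)$.

These conditions are preserved by $\theta$ and by the one-parameter groups $\exp(ce_{i,n})$ and $\exp(cf_{i,n})$. They are also preserved by $\exp(\widehat{\mathfrak g}\otimes\mathfrak m)$ for any nilpotent ideal $\mathfrak m\subset R$. ∎

### 5.2. Sections and formal neighborhoods

**5.2.1. Proof of Theorem B(b).** By proposition 5.1.2 it suffices to show that $W(m)^*\to H^0(S(Q),\mathcal O(m))$ is bijective. It is injective, because the coefficients of $(\exp(b)v_0)^{\otimes m}$ span $W(m)$ as $b$ runs over $\mathfrak n\otimes\mathfrak m$ for all test rings.

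Next, $H^0(Z^\gamma,\mathcal O(m))=A^\gamma_m$. Indeed, on the chart $M_0(1)\ne0$ a section is an element of some $A^\gamma_{m+k}$. On the generic fiber $(\mathbb P^1)^X$ it has degree at most $m$ in each $y_r$. By remark 2.2.3 it lies in $A_m^\gamma$.

Now let $s$ be a section on $S(Q)$. Each infinitesimal neighborhood of $Z_0^\gamma$ in $Z^\gamma$ maps to $\overline S_0\cap\mathbb P(W)=S(Q)$. By the theorem on formal functions, the pullbacks of $s$ define an element of the completion of $A^\gamma_m$ at $\Lambda_\gamma^+$. So the restriction of $s$ to $Z_0^\gamma$ comes from $A_m$.

For each $\gamma$, the elements of $W(m)^*$ that agree with $s$ on $Z_0^\gamma$ thus form a nonempty closed affine subspace. These subspaces decrease with $\gamma$. Since $W(m)^*$ is linearly compact, they have a common point. ∎

**5.2.2. Proof of Theorem B(c).** We first show that a homogeneous vector $v$ of weight $\nu$, tangent to $\mathcal G(Q)$ at $L_\mu$, lies in $\widehat{\mathfrak g}v_\mu$. For $\nu\not\ge\mu$ this is lemma 3.1.3. The case $\nu>\mu$ follows by applying $\theta$.

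Let $\nu=\mu$, and subtract a multiple of $v_\mu$ so that the coefficient of $v_\mu$ in $v$ is zero. After a translation, $v\in\Lambda_\beta^\vee v_{-\beta}$ is tangent to $\overline S_0$ at $L_{-\beta}$. Differentiating the last relation in corollary 2.2.4(b) shows that $v$ is a derivation of $\Lambda_\beta$ at $\beta[0]$. Under $\Lambda_\beta^\vee\subset\mathsf F$, such derivations are linear combinations of the $x_{i,n}$. The $x_{i,n}$ and the scalars belong to $\widehat{\mathfrak g}$ by (1).

Now let $\tau$ lift $v_\mu$ to a test ring. If $\tau\equiv v_\mu$ modulo $\mathfrak m^k$, then $\tau-v_\mu$ is tangent modulo $\mathfrak m^{k+1}$. So we can remove it using $\exp(\widehat{\mathfrak g}\otimes\mathfrak m^k)$. By induction, $\tau=\exp(b)v_\mu$ for some $b\in\widehat{\mathfrak g}\otimes\mathfrak m$. Such points lift along surjections of test rings, which is formal smoothness. ∎

**5.2.3. Proof of Theorem B(d).** By lemma 5.1.1, $\mathrm{Gr}^\lambda\cap\mathbb P(V)$ is closed in $t^\lambda S(Q)$, hence in $t^\lambda\mathcal G(Q)$. It remains to see that the decomposition of Theorem A(c) respects finite vectors.

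Take $a_0=b_0=0$ in the proof of theorem 3.2.2(b). If $\tau$ is a finite sum, then at each step $a$, $b$ and $\zeta$ are finite sums.

Conversely, any lift $(\exp b,\zeta)$ of $o$ to a test ring has only finitely many nonzero coordinates. Indeed, it factors through a finite dimensional bigraded quotient of $\mathbb C[\mathcal M(\lambda,\mu)]$, and each bidegree contains finitely many coordinates. So $\exp(a)\exp(b)\zeta$ is a finite sum whenever $a$ is. ∎

**5.2.4. Some expectations.** The following statements are not proved here.

Replacing $w^\lambda$ by a product $\prod_k(w-z_k)^{\lambda^{(k)}}$ should give Beilinson–Drinfeld Schubert varieties, whose slices are the deformed Coulomb branches. Using more tensor factors should give convolution varieties.

We have treated only the classical loop Grassmannian on the additive curve. With the dilation torus of [MYZ], the function $\kappa$ acquires shifted diagonals. We expect the spaces $A_{m,m'}$ to deform accordingly, to duals of modules over the positive part of the affine quantum group. It would also be interesting to compare $\mathrm{Gr}^\lambda$ with the Schubert prestacks of [BV].
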